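\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\U{\mathbb{U}}
\newcommand\W{\mathbb{W}}
\newcommand\V{\mathbb{V}}
\renewcommand\S{\mathbb{S}}
\renewcommand\ker{\mathcal{N}}
\newcommand\ran{\mathcal{R}}
\newcommand\DD{\mathscr{D}}
\newcommand\fa{\mathfrak{a}}
\newcommand\dom{\operatorname{dom}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\inc{\operatorname{inc}}
\newcommand\cinc{\operatorname{cinc}}
\newcommand\curl{\operatorname{curl}}
\newcommand\grad{\operatorname{grad}}
\newcommand\deff{\operatorname{def}}
\newcommand\dev{\operatorname{dev}}
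\renewcommand\div{\operatorname{div}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title{The Kato square root problem for differential complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hodge--Dirac and Hodge--Laplace operators of differential complexes with bounded measurable, possibly complex, material coefficients. The differentials may have arbitrary orders and infinite dimensional kernels. We prove that the Hodge--Dirac operator has a bounded holomorphic functional calculus. On the whole space it suffices that the differentials have constant rank. On a bounded Lipschitz domain it suffices that, in addition, the complex and its adjoint admit regular decompositions. Consequently Kato's square root estimate holds, with Lipschitz dependence on the coefficients, in every degree of the elasticity, Hessian, $\div\div$, and conformal complexes, and of all the other complexes constructed by Arnold and Hu, with natural or essential boundary conditions.
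\end{abstract}

\maketitle

\section{Introduction}

Differential complexes organize many of the equations of continuum physics, and their analytic properties underlie the finite element exterior calculus \cite{AFW}. The complex itself is kinematic. The material enters through the inner products, and for a composite or an absorbing medium the coefficients defining them are discontinuous, anisotropic, and possibly complex. The Hodge decomposition and the solvability of the Hodge--Laplace problem survive such roughness for soft reasons. Two finer questions go back to Kato \cite{Kato}. Is the domain of the square root of the Hodge Laplacian the energy space? Does the square root depend regularly on the coefficients? For abstract operators both answers can be negative \cite{Mc72,Mc82}. In this paper we answer both affirmatively for complexes whose differentials have arbitrary orders.

The model for our results is the $L^2$ de~Rham complex on $\R^n$,
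\[
0\to L^2\Lambda^0\xrightarrow{d}L^2\Lambda^1\xrightarrow{d}\cdots\xrightarrow{d}L^2\Lambda^n\to0.
\]
A material is a bounded measurable matrix field $B$ with uniformly positive real part, acting on the forms of each degree. Its Hodge--Dirac operator is $\Pi_B=d+B^{-1}d^*B$, and its Hodge Laplacian is $\Pi_B^2$. Axelsson, Keith, and McIntosh \cite{AKM1} established the following properties.
\begin{itemize}
\item The operator $f(\Pi_B)$ is bounded on $L^2$ for every bounded holomorphic function $f$ on a suitable double sector.
\item The square root of $\Pi_B^2$ has the same domain as $\Pi_B$, and $\|(\Pi_B^2)^{1/2}u\|$ is equivalent to $\|du\|+\|d^*Bu\|$.
\item The operator $f(\Pi_B)$ is a Lipschitz function of $B\in L^\infty$.
\end{itemize}
In degree zero the second property contains Kato's conjecture for divergence form operators, which was settled by Auscher, Hofmann, Lacey, McIntosh, and Tchamitchian \cite{AHLMT}.

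Elasticity, plate theory, and relativity lead to other complexes. An example is the elasticity complex in three dimensions,
\begin{equation}\label{elas}
0\to L^2\otimes\V\xrightarrow{\deff}L^2\otimes\S\xrightarrow{\inc}L^2\otimes\S\xrightarrow{\div}L^2\otimes\V\to0,
\end{equation}
where $\V$ and $\S$ are the spaces of vectors and symmetric matrices, $\deff$ is the symmetric gradient, and the incompatibility operator $\inc$ has order two. Arnold and Hu \cite{AH} obtained this and many other complexes from the de~Rham complex by a Bernstein--Gelfand--Gelfand (BGG) construction. They showed that closed ranges, regular decompositions, and compactness on Lipschitz domains carry over to the new complexes; see also \cite{CH}. The three properties listed above cannot be carried over in the same way. They depend on the $L^2$ inner products, while the cochain maps of the construction contain derivatives.

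The known solutions of Kato's problem do not apply either. They fall into two groups. The first concerns first order operators, on the whole space \cite{AHLMT,AKM1,HMP} or on domains \cite{AT,AKM2,EHT,BEH}, and uses the boundedness of the commutator of the operator with a cutoff function. The second concerns coercive systems of higher order on the whole space \cite{AHMT}, whose energy controls all the derivatives in such a commutator. The operator $\inc$ is in neither group. If $e=\deff u$ with $u\in H^1$, then $\inc e=0$, but $\inc(\chi e)$ involves second derivatives of $u$. Thus the energy space is not even closed under multiplication by smooth functions. The same difficulty arises for $\div\div$, for $\grad\curl$, and for the third order operator of the conformal complex. On the whole space, with a constant weight on the domain of the operator, one can sometimes restore coercivity by fixing a gauge. In general this is not available with rough weights on both sides, or in the presence of a boundary.

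We show that the three properties nevertheless hold. In Section~\ref{sec:prelim} we introduce the operators and boundary conditions, and construct a substitute for multiplication by a cutoff function. The main results are stated in Section~\ref{sec:results}. In the terms of \cite{AH}, they say that Kato's estimate is one more consequence of regular decomposition. We apply them in Section~\ref{sec:appl} to all the complexes of \cite{AH}, and to mixed boundary conditions. The proofs are in Section~\ref{sec:proof} and Appendix~1.

We close with a word on the sources of the method and on its limits. The operator theory is that of \cite{AKM1}. The principal part approximation and the stopping time argument come from \cite{AHLMT}, and our test functions are modeled on those of \cite{AKM1}. That a boundary layer is negligible is also the basis of \cite{AKM2,EHT,BEH}, where it is expressed through fractional Sobolev regularity. The new ingredients are the cutoff operators of Lemma~\ref{lem:cut}, the resulting localization of resolvents in the absence of coercivity, and the comparison in Lemma~\ref{lem:comp}, which treats all boundary conditions at once. We work in $L^2$ only. The differentials have constant coefficients, and the material coefficients are pointwise accretive.

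\section{Constant rank operators and their properties}\label{sec:prelim}

Throughout, $n\ge2$ and $\Omega$ is either $\R^n$ or a bounded Lipschitz domain in $\R^n$. Fields take values in finite dimensional complex inner product spaces. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm, $\|\cdot\|_m$ for the $H^m$ norm, and $\ker$ and $\ran$ for kernels and ranges. The notation $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$.

Let $D=\sum_{|\alpha|=m}D_\alpha\partial^\alpha$ be a nonzero homogeneous operator of order $m\ge1$ with constant coefficients, taking $\U$-valued fields to $\W$-valued fields. It has \emph{constant rank over $\R$} if the rank of $D(\zeta)=\sum D_\alpha\zeta^\alpha$ is the same for all $\zeta\in\R^n\setminus0$. It has \emph{constant rank over $\C$} if this holds for all $\zeta\in\C^n\setminus0$. Both properties pass to the formal adjoint.

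Let $r$ be the largest rank of $D(\zeta)$ over $\C^n$. It is attained at real points, since a polynomial which vanishes on $\R^n$ is zero. Let $\mathfrak J$ be the ideal generated by the $r\times r$ minors of $D(\zeta)$. The following form of Cramer's rule is related to the construction of potentials in \cite{Raita,GS}.

\begin{lemma}\label{lem:alg}
For every homogeneous $q\in\mathfrak J$ of degree $N$ there are matrices $A_q$ and $G_q$ of homogeneous polynomials, of degrees $N$ and $N-m$, such that
\begin{equation}\label{cramer}
qI=A_q+G_qD,\qquad DA_q=0.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat a nonzero minor $q=\det D_{IJ}$, with rows $I$ and columns $J$. Let $G_q$ have the adjugate of $D_{IJ}$ in rows $J$ and columns $I$, and zeros elsewhere. Where $q\ne0$ the matrix $D$ has rank $r$, so $DG_qD=qD$. By continuity this holds everywhere. Set $A_q=qI-G_qD$.
\end{proof}

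\subsubsection*{Regular decomposition}
A \emph{realization} of $D$ is a closed operator from $L^2(\Omega)\otimes\U$ to $L^2(\Omega)\otimes\W$ which acts as $D$ in the sense of distributions and whose domain contains $C_0^\infty(\Omega)\otimes\U$. We denote it again by $D$. Its adjoint $D^*$ is a realization of the formal adjoint. The \emph{maximal} realization has domain $\{u\in L^2: Du\in L^2\}$ and corresponds to natural boundary conditions. The \emph{minimal} one is the closure of $D$ on $C_0^\infty$ and corresponds to essential boundary conditions. Taking adjoints interchanges the two types, and on $\R^n$ they coincide.

Suppose that $\Omega$ is bounded. We call a closed set $\Gamma\subset\partial\Omega$ \emph{thick} if $\mathcal H^{n-1}(\Gamma\cap B(x,\rho))\gtrsim\rho^{n-1}$ for $x\in\Gamma$ and $\rho\le1$. The empty set and $\partial\Omega$ are thick. Let $H^m_\Gamma$ consist of the fields in $H^m(\Omega)$ whose derivatives of order less than $m$ have zero trace on $\Gamma$.

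\begin{definition}\label{def:reg}
A realization $D$ is \emph{regular} if there is a thick set $\Gamma$ such that $\dom D$ contains all fields in $C^\infty(\bar\Omega)\otimes\U$ which vanish near $\Gamma$, and
\begin{equation}\label{regdec}
\dom D=(H^m_\Gamma\cap\dom D)+\ker(D).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:pot}
If $D$ is regular, then each $v\in\ran(D)$ equals $D\psi$ for some $\psi\in H^m_\Gamma\cap\dom D$ with $\|\psi\|_m\lesssim\|v\|$.
\end{lemma}

\begin{proof}
The space $H^m_\Gamma\cap\dom D$ is closed in $H^m$. By the open mapping theorem, for $u\in\dom D$ it contains a field $\psi$ with $D\psi=Du$ and $\|\psi\|_m\lesssim\|u\|+\|Du\|$. If $u\perp\ker(D)$, then $u$ is the orthogonal projection of $\psi$ onto $\ker(D)^\perp$. Rellich's theorem therefore shows that $\dom D\cap\ker(D)^\perp$ is compactly imbedded in $L^2$. The usual contradiction argument gives $\|u\|\lesssim\|Du\|$ on this space, and the lemma follows.
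\end{proof}

For the maximal realizations of the operators in \cite{AH}, the decomposition \eqref{regdec} is \cite[Theorem~3]{AH}, which rests on \cite{CM}. We need both boundary conditions, and obtain them from the symbol.

\begin{theorem}\label{thm:reg}
If $D$ has constant rank over $\C$, then its maximal and minimal realizations on a bounded Lipschitz domain are regular.
\end{theorem}

The proof is in Appendix~1.

\subsubsection*{Cutoff operators}
For $U\subset\R^n$ and $\rho>0$ put $U^\rho=\{x:\dist(x,U)<\rho\}$. The energy density at scale $t>0$ is
\[
e_t(u)=|u|^2+t^{2m}|Du|^2.
\]
We cannot multiply a field of finite energy by a cutoff function. Instead we split it locally into a gauge part and a regular part, and cut off the potential of the former.

\begin{lemma}\label{lem:cut}
Let $D$ have constant rank over $\R$, let $U\subset\R^n$ be open, and let $t>0$. There is a linear operator $M$, defined on the fields $u$ on $U^{2t}$ with $e_t(u)\in L^1(U^{2t})$, such that $Mu$ and $DMu$ belong to $L^2(\R^n)$,
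\[
Mu=u\ \text{ on }U,\qquad \supp Mu\subset U^t,
\]
and, for every measurable $S\subset\R^n$,
\begin{equation}\label{cutbd}
\int_Se_t(Mu)\lesssim\int_{S^t\cap U^{2t}}e_t(u).
\end{equation}
The constant depends only on $D$.
\end{lemma}

\begin{proof}
By dilation we may take $t=1$. Let $q=\sum\Delta\bar\Delta$, where $\Delta$ runs over the $r\times r$ minors and the bar conjugates coefficients. Then $q\in\mathfrak J$ is homogeneous of degree $N=2mr$ and positive on $\R^n\setminus0$, so $q(\partial)$ is elliptic. Truncating a fundamental solution, we obtain a distribution $k$ and a smooth function $\sigma$, both supported in $\{|x|\le1/2\}$, with $q(\partial)k=\delta-\sigma$. It follows that $|\hat k(\xi)|\lesssim(1+|\xi|)^{-N}$.

Let $u_0$ and $u_1$ be the extensions of $u$ and $Du$ by zero outside $U^2$, and set
\[
p=k*u_0,\qquad w=\sigma*u_0+G_q(\partial)k*u_1.
\]
Then $\|p\|_N+\|w\|_m\lesssim\|u_0\|+\|u_1\|$, and \eqref{cramer} gives $u=A_q(\partial)p+w$ on $U^1$. Choose a smooth $\chi$, equal to $1$ on $U$ and supported in $U^1$, whose derivatives are bounded independently of $U$. Define
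\[
Mu=A_q(\partial)(\chi p)+\chi w.
\]
Since $DA_q=0$, we have $DMu=D(\chi w)$. This proves all the assertions, with $S=\R^n$ in \eqref{cutbd}. These formulas for $Mu$ and $DMu$ are bounded in $L^2$ for arbitrary pairs $u_0,u_1\in L^2$. Their values on $S$ do not change if $u_0$ and $u_1$ are replaced by zero outside $S^1$. Hence \eqref{cutbd} holds in general.
\end{proof}

\section{The Hodge--Dirac operator and its functional calculus}\label{sec:results}

In this section we state the main results. We consider a Hilbert complex
\begin{equation}\label{cplx}
0\to L^2(\Omega)\otimes\W^0\xrightarrow{D^0}L^2(\Omega)\otimes\W^1\to\cdots\xrightarrow{D^{l-1}}L^2(\Omega)\otimes\W^l\to0,
\end{equation}
so that $\ran(D^{k-1})\subset\ker(D^k)$. Each $D^k$ is a realization of a homogeneous operator, whose order may depend on $k$.

\begin{definition}
The complex \eqref{cplx} is \emph{admissible} if each $D^k$ has constant rank over $\R$ and, in case $\Omega$ is bounded, each $D^k$ and each $(D^k)^*$ is regular.
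\end{definition}

By Theorem~\ref{thm:reg}, a complex of operators of constant rank over $\C$ is admissible on every bounded Lipschitz domain, both with the maximal and with the minimal realizations.

A measurable matrix field $b$ is \emph{accretive} if there are $\kappa,K>0$ such that
\begin{equation}\label{accr}
|b(x)|\le K,\qquad \Re\langle b(x)y,y\rangle\ge\kappa|y|^2
\end{equation}
for almost all $x$ and all $y$. Then $|\arg\langle b(x)y,y\rangle|\le\omega$ for some $\omega<\pi/2$, which we call an angle of $b$. The fields $b^{-1}$ and $b^*$ are accretive with the same angle.

Let $\mathscr H$ be the direct sum of the spaces in \eqref{cplx} and let $\DD=\bigoplus D^k$. Given accretive fields $B_k$ acting on $\W^k$, with a common angle $\omega$, put $B=\bigoplus B_k$ and
\[
\Pi_B=\DD+B^{-1}\DD^*B,\qquad \dom\Pi_B=\dom\DD\cap B^{-1}\dom\DD^*.
\]
If $B$ is Hermitian, then $\Pi_B^2$ is the Hodge Laplacian for the inner product $(B\,\cdot,\cdot)$.

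The following facts hold for any Hilbert complex \cite[Sections~2 and~4]{AKM1}. There is a Hodge decomposition, with bounded projections,
\begin{equation}\label{hodge}
\mathscr H=\ker(\Pi_B)\oplus\overline{\ran(\DD)}\oplus B^{-1}\overline{\ran(\DD^*)}.
\end{equation}
The operator $\Pi_B$ is closed and densely defined, and its adjoint is $\DD^*+B^*\DD(B^*)^{-1}$. Its spectrum lies in the closure of the double sector
\[
S_\mu=\{z\ne0:|\arg z|<\mu\text{ or }|\arg(-z)|<\mu\}
\]
for every $\mu\in(\omega,\pi/2)$, and $\|(z-\Pi_B)^{-1}\|\lesssim|z|^{-1}$ for nonzero $z\notin S_\mu$. Thus $f(\Pi_B)$ is defined, as a possibly unbounded operator, for every bounded holomorphic $f$ on $S_\mu$. We let it vanish on $\ker(\Pi_B)$.

\begin{theorem}\label{thm:main}
Suppose that the complex \eqref{cplx} is admissible, and let $\omega<\mu<\pi/2$. Then
\[
\|f(\Pi_B)u\|\le C\sup_{S_\mu}|f|\,\|u\|,\qquad u\in\mathscr H,
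\]
for all bounded holomorphic $f$ on $S_\mu$. The constant depends on $B$ only through $\kappa$, $K$, and $\omega$.
\end{theorem}

The proof is given in Section~\ref{sec:proof}. The next two corollaries answer the two questions of the introduction.

\begin{corollary}[Square root estimate]\label{cor:kato}
For an admissible complex, $(\Pi_B^2)^{1/2}$ has the same domain as $\Pi_B$, and
\[
\|(\Pi_B^2)^{1/2}u\|\approx\|\DD u\|+\|\DD^*Bu\|.
\]
In particular, let $D$ be a homogeneous operator of any order, and suppose that one of the following holds:
\begin{itemize}
\item $\Omega=\R^n$ and $D$ has constant rank over $\R$;
\item $\Omega$ is a bounded Lipschitz domain, $D$ has constant rank over $\C$, and the realization is the maximal or the minimal one.
\end{itemize}
Then, for all accretive $a$ and $b$, the operator $L=aD^*bD$ satisfies
\begin{equation}\label{kato}
\dom\sqrt L=\dom D,\qquad\|\sqrt L\,u\|\approx\|Du\|.
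\end{equation}
\end{corollary}

\begin{proof}
Let $\sgn z=\pm1$ according to the sign of $\Re z$. By Theorem~\ref{thm:main}, $\sgn\Pi_B$ is bounded, and it is its own inverse on $\overline{\ran(\Pi_B)}$. Hence $(\Pi_B^2)^{1/2}=(\sgn\Pi_B)\Pi_B$, with equality of domains, and the first estimate follows from \eqref{hodge}. For \eqref{kato}, take the complex whose only differential is $D$, with $B_0=a^{-1}$ and $B_1=b$. Then $\Pi_B^2$ restricts to $L$ in degree zero.
\end{proof}

\begin{corollary}[Dependence on the material]\label{cor:lip}
Let the complex be admissible, and let $B$ and $B'$ have the same $\kappa$, $K$, and $\omega$. Then, for $\omega<\mu<\pi/2$,
\[
\|f(\Pi_B)-f(\Pi_{B'})\|\lesssim\sup_{S_\mu}|f|\,\|B-B'\|_{L^\infty}.
\]
In the setting of \eqref{kato}, with $L'=a'D^*b'D$,
\begin{equation}\label{lip}
\|\sqrt L\,u-\sqrt{L'}\,u\|\lesssim(\|a-a'\|_{L^\infty}+\|b-b'\|_{L^\infty})\|Du\|.
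\end{equation}
\end{corollary}

\begin{proof}
Assume $B\ne B'$ and let $B(z)=B+z(B'-B)/\|B'-B\|_{L^\infty}$. On a disc $|z|<\rho$, whose radius depends only on $\kappa$, $K$, and $\mu-\omega$, these fields are uniformly accretive with angle $(\omega+\mu)/2$. By Theorem~\ref{thm:main} their functional calculi are uniformly bounded. Under these conditions $f(\Pi_{B(z)})$ is holomorphic in $z$ \cite[Section~6]{AKM1}. If $\|B-B'\|_{L^\infty}<\rho$, the first estimate follows from the Schwarz lemma, and otherwise it follows from Theorem~\ref{thm:main}. It implies \eqref{lip} because $(\sqrt L\,u,0)=(\sgn\Pi_B)(0,Du)$.
\end{proof}

Theorem~\ref{thm:main} is a consequence of an estimate for a single operator. Given a realization $D$, accretive fields $a$ and $b$, and $t>0$, define
\[
\fa_t(u,\varphi)=(a^{-1}u,\varphi)+t^{2m}(bDu,D\varphi),\qquad u,\varphi\in\dom D.
\]
This form is bounded and coercive for the norm $(\int_\Omega e_t(u))^{1/2}$, uniformly in $t$. For $f,g\in L^2$ the Lax--Milgram lemma therefore defines $R_tf,\Theta_tg\in\dom D$ by
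\begin{equation}\label{deftheta}
\fa_t(R_tf,\varphi)=(a^{-1}f,\varphi),\qquad\fa_t(\Theta_tg,\varphi)=t^m(bg,D\varphi),\qquad\varphi\in\dom D.
\end{equation}

\begin{theorem}\label{thm:sq}
Let $D$ have constant rank over $\R$ and, if $\Omega$ is bounded, let the realization be regular. Then
\begin{equation}\label{sq}
\int_0^\infty\|\Theta_tv\|^2\,\frac{dt}t\lesssim\|v\|^2,\qquad v\in\ran(D).
\end{equation}
The constant depends on $a$ and $b$ only through the constants in \eqref{accr}.
\end{theorem}

\section{Applications}\label{sec:appl}

To apply these results we must verify that a complex is admissible. For natural and essential boundary conditions this is a matter of linear algebra.

\subsection{Complexes from the BGG construction}

\begin{proposition}\label{prop:bgg}
Every operator in the complexes derived in \cite[Section~4]{AH} has constant rank over $\C$. Hence these complexes are admissible on $\R^n$, and on every bounded Lipschitz domain with natural or essential boundary conditions.
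\end{proposition}

\begin{proof}
Fix $\zeta\in\C^n\setminus0$ and replace $\partial$ by $\zeta$ in one of the diagrams of \cite{AH}. The anticommutativity relations are polynomial identities, so they persist, and the linking maps are unchanged. We may therefore apply \cite[Theorem~6]{AH}, taking each of its Hilbert spaces $V^i$ to be $\C$. That theorem bounds the dimension of the cohomology of the output complex by the sum of the dimensions for the two input complexes.

The de~Rham symbol sequence, given by exterior multiplication by $\zeta$, is exact. So the symbol sequence of each output complex is exact, including those obtained by iterating the construction. In a finite exact sequence the ranks are alternating sums of the dimensions of the spaces, and hence do not depend on $\zeta$.
\end{proof}

This covers, in every dimension, the complexes built from forms with values in alternating forms. The last step of the proof applies equally to any complex of homogeneous operators whose symbol sequence is exact at all nonzero complex frequencies.

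\subsection{Examples in three dimensions}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and consider \eqref{elas} with the maximal realizations. For the middle operator, \eqref{kato} reads
\[
\big\|(a\,\inc^*b\,\inc)^{1/2}e\big\|\approx\|\inc e\|,
\]
for all accretive fields $a,b$ of fourth order tensors. The domain of the square root is exactly $\{e\in L^2\otimes\S:\inc e\in L^2\otimes\S\}$.

The full Hodge Laplacian on strains mixes a second order and a fourth order operator. By Corollary~\ref{cor:kato}, its square root is defined exactly on the strains $e$ for which $\inc e$ and $\div(B_1e)$ are square integrable and the stress $B_1e$ has zero traction. Here $B_1$ may be any bounded measurable accretive elasticity tensor.

The same conclusions hold in each degree of the Hessian, $\div\div$, $\grad\curl$, $\curl\div$, and $\grad\div$ complexes, and of the two conformal complexes of \cite{AH}. For example, \eqref{kato} holds for the third order operator $\cinc$ on symmetric trace-free matrix fields, in which case $L$ has order six and an infinite dimensional kernel.

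\subsection{Mixed boundary conditions}

Let $\Gamma$ be the closure of a relatively open subset of $\partial\Omega$, and assume that $\Omega$ and this subset form a bounded strong Lipschitz pair in the sense of \cite{PS1}. Then $\Gamma$ and the closure of its complement in $\partial\Omega$ are thick. Realize each differential as the closure of its restriction to the smooth fields vanishing near $\Gamma$.

Pauly and Schomburg \cite{PS1,PS2,PS3} treat the de~Rham complex and, in three dimensions, the elasticity, Hessian, and $\div\div$ complexes. They prove that the adjoints are the corresponding realizations for the complementary part of the boundary, and that all these realizations have regular decompositions \eqref{regdec}. Thus these complexes are admissible. Theorem~\ref{thm:main} and its corollaries, including \eqref{kato} and \eqref{lip} for each differential, hold for them with mixed boundary conditions.

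\subsection{Evolution equations}

Let $L=D^*bD$, with $D$ as in Corollary~\ref{cor:kato}. This operator is m-accretive and generates a bounded analytic semigroup. Its quadratic estimates \cite{ADM} and \eqref{kato} give
\[
\int_0^\infty\|Le^{-sL}u_0\|^2\,ds\approx\|\sqrt L\,u_0\|^2\approx\|Du_0\|^2.
\]
Thus the solution of $\dot u+Lu=0$ has a square integrable time derivative exactly when its initial value has finite energy.

If $b$ is Hermitian, then \eqref{kato} for this $L$ is elementary, but \eqref{lip} is not. When $b$ is a Lipschitz function of time with values in $L^\infty$, it shows that $\sqrt L$ is a Lipschitz function of time with values in the bounded operators from $\dom D$ to $L^2$. Regularity of this kind, needed for wave equations with time-dependent coefficients, was one of the original motivations for the square root problem.

\section{Proof of main results}\label{sec:proof}

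We proceed in three steps. In Section~\ref{step1} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:sq}. In Section~\ref{step2} we prove Theorem~\ref{thm:sq} on $\R^n$. In Section~\ref{step3} we compare the operators $\Theta_t$ on $\Omega$ and on $\R^n$, and so obtain the theorem on a domain.

We shall use repeatedly that, by \eqref{deftheta},
\begin{equation}\label{unif}
\int_\Omega e_t(\Theta_tg)\lesssim\|g\|^2,\qquad\|R_tf\|\lesssim\|f\|.
\end{equation}
Moreover, $\psi=R_t\psi+t^m\Theta_tD\psi$ for $\psi\in\dom D$, as one sees by inserting both sides in $\fa_t$. Hence
\begin{equation}\label{gain}
\|\Theta_tD\psi\|\lesssim t^{-m}\|\psi\|,\qquad\psi\in\dom D.
\end{equation}

\subsection{From the square function estimate to the functional calculus}\label{step1}

Put $Q_s=s\Pi_B(1+s^2\Pi_B^2)^{-1}$. By McIntosh's theorem \cite{Mc86,ADM}, Theorem~\ref{thm:main} follows if
\begin{equation}\label{quad}
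\int_0^\infty\|Q_sv\|^2\,\frac{ds}s\lesssim\|v\|^2,\qquad v\in\mathscr H,
\end{equation}
and the same estimate holds for $\Pi_B^*$.

First let $v\in\ran(D^k)$. Let $m$ be the order of $D^k$, and define $\Theta_t$ using $D^k$, $a=B_k^{-1}$, and $b=B_{k+1}$. Put
\[
s=t^m,\qquad u=\Theta_tv,\qquad h=v-sD^ku.
\]
The definition \eqref{deftheta} says that $Bh\in\dom\DD^*$ and $Bu=s\DD^*Bh$. Since $\DD h=0$, we get $s\Pi_Bh=u$. Since $\DD^*Bu=0$, we get $s\Pi_Bu=v-h$. Thus $(1+s^2\Pi_B^2)h=v$ and $Q_sv=\Theta_tv$. By Theorem~\ref{thm:sq} and Fatou's lemma, \eqref{quad} holds on $\overline{\ran(\DD)}$.

The adjoint complex is also admissible, and $B\Pi_BB^{-1}=\DD^*+B\DD B^{-1}$ is its Hodge--Dirac operator for the coefficient $B^{-1}$. The same argument therefore gives \eqref{quad} on $B^{-1}\overline{\ran(\DD^*)}$. As $Q_s$ vanishes on $\ker(\Pi_B)$, the Hodge decomposition \eqref{hodge} gives \eqref{quad} on $\mathscr H$. Finally, $\Pi_B^*$ is the Hodge--Dirac operator of the adjoint complex for $(B^*)^{-1}$, so it satisfies \eqref{quad} too.

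\subsection{The estimate on the whole space}\label{step2}

In this subsection $\Omega=\R^n$. We begin by showing that $\Theta_t$ is localized at scale $t$. The usual commutator argument is replaced by Widman's hole-filling argument \cite{Widman}, applied with the operators of Lemma~\ref{lem:cut}.

\begin{lemma}\label{lem:off}
There is $c>0$ such that, if $g$ is supported in a set $S$, then
\[
\int_{\dist(x,S)>\rho}e_t(\Theta_tg)\lesssim e^{-c\rho/t}\|g\|^2,\qquad\rho\ge0,\ t>0.
\]
\end{lemma}

\begin{proof}
Write $u=\Theta_tg$, $d=\dist(\cdot,S)$, and $J(\rho)=\int_{d>\rho}e_t(u)$. Let $M$ be the cutoff operator for $U=\{d>\rho+2t\}$. Then $Mu$ is supported in $\{d>\rho+t\}$, so $\fa_t(u,Mu)=0$.

The part of $\Re\fa_t(u,Mu)$ coming from $U$ is bounded below by a positive multiple of $J(\rho+2t)$. The rest is an integral over $Z=\{\rho+t<d\le\rho+2t\}$. Since $Z^t\subset\{\rho<d<\rho+3t\}$, the Cauchy--Schwarz inequality and \eqref{cutbd} give
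\[
J(\rho+3t)\le J(\rho+2t)\le C\big(J(\rho)-J(\rho+3t)\big).
\]
Hence $J(\rho+3t)\le\frac C{C+1}J(\rho)$. Iterate, and use \eqref{unif}.
\end{proof}

Let $Q$ be a cube of side $\ell\ge t$, and let $Q_j=Q+\ell j$ for $j\in\mathbb Z^n$. The lemma gives, with a new $c>0$,
\begin{equation}\label{off}
\|\Theta_tg\|_{L^2(Q)}\lesssim\sum_je^{-c\dist(Q,Q_j)/t}\|g\|_{L^2(Q_j)}.
\end{equation}
So $\Theta_t$ extends to bounded fields $g$ by the series $\sum_j\Theta_t(1_{Q_j}g)$, which converges in $L^2_{\rm loc}$. We define the matrix field $\gamma_t$ by $\gamma_t(x)w=(\Theta_tw)(x)$ for constant $w\in\W$.

Let $E_t$ be the operator which averages over the dyadic cubes of side $\ell$, where $\ell/2<t\le\ell$. From \eqref{off},
\begin{equation}\label{gam}
\int_Q|\gamma_t|^2\lesssim|Q|\quad\text{if }\ell(Q)\ge t,\qquad\|\gamma_tE_tg\|\lesssim\|g\|.
\end{equation}

We also need an elementary bound for averages. If $P$ is a homogeneous constant coefficient operator of order $k$, $Q$ is a cube of side $\ell$, and $0<s\le1$, then
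\begin{equation}\label{avg}
|Q|^{-1/2}\Big|\int_QPh\Big|\lesssim s^{1/2}\|Ph\|_{L^2(Q)}+(s\ell)^{-k}\|h\|_{L^2(Q)}.
\end{equation}
To see this, take $\chi\in C_0^\infty(Q)$ equal to $1$ outside a layer of width $s\ell$ along $\partial Q$. Apply the Cauchy--Schwarz inequality to $\int_Q(1-\chi)Ph$, and integrate by parts in $\int_Q\chi Ph$.

Finally, fix $\eta\in C_0^\infty(B(0,1))$ with $\hat\eta(\xi)=1+O(|\xi|^{m+1})$, and let $\eta_t=t^{-n}\eta(\cdot/t)$. By Plancherel's theorem,
\begin{equation}\label{planch}
\int_0^\infty t^{-2m}\|\Psi-\eta_t*\Psi\|^2\,\frac{dt}t\lesssim\|\nabla^m\Psi\|^2,\qquad\Psi\in H^m(\R^n).
\end{equation}

\begin{lemma}\label{lem:pp}
For $v\in\ran(D)$,
\[
\int_0^\infty\|\Theta_tv-\gamma_tE_tv\|^2\,\frac{dt}t\lesssim\|v\|^2.
\]
\end{lemma}

\begin{proof}
We write
\[
\Theta_tv-\gamma_tE_tv=\Theta_t(v-\eta_t*v)+(\Theta_t-\gamma_tE_t)(\eta_t*v)+\gamma_tE_t(\eta_t*v-v)
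\]
and estimate the three terms in turn.

Let $v=D\psi$, and let $\hat\Psi(\xi)$ be the orthogonal projection of $\hat\psi(\xi)$ onto $\ker(D(\xi))^\perp$. Since the rank is constant, $|\xi|^m|\hat\Psi|\lesssim|\hat v|$. Thus $\Psi\in H^m$, $D\Psi=v$, and $\|\nabla^m\Psi\|\lesssim\|v\|$. The first term is now controlled by \eqref{gain} and \eqref{planch}.

Let $h\in H^1$, and let $h_Q$ be its mean over a cube $Q$ used by $E_t$. On $Q$ we have $(\Theta_t-\gamma_tE_t)h=\Theta_t(h-h_Q)$. By the Poincar\'e inequality, $\|h-h_Q\|_{L^2(Q_j)}$ is bounded by a power of $2+|j|$ times $t\|\nabla h\|_{L^2((2|j|+1)Q)}$. Inserting this in \eqref{off} and summing over $Q$, we get
\[
\|(\Theta_t-\gamma_tE_t)h\|\lesssim t\|\nabla h\|.
\]
With $h=\eta_t*v$, Plancherel's theorem controls the second term.

For the third term, write $v=\sum_jv_j$, where $\hat v_j$ is the restriction of $\hat v$ to $2^j\le|\xi|<2^{j+1}$. We claim that
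\[
\|E_t(\eta_t*v_j-v_j)\|\lesssim\min\{2^jt,(2^jt)^{-1/3}\}\|v_j\|.
\]
For $2^jt\le1$ this follows from $|\hat\eta(\xi)-1|\lesssim|\xi|$. For $2^jt>1$ we have $\|\eta_t*v_j\|\lesssim(2^jt)^{-1}\|v_j\|$. Also, each component of $v_j$ has the form $\div h$ with $\|h\|\lesssim2^{-j}\|v_j\|$. Applying \eqref{avg} with $s=(2^jt)^{-2/3}$ and summing over cubes gives $\|E_tv_j\|\lesssim(2^jt)^{-1/3}\|v_j\|$. This proves the claim. Schur's test and \eqref{gam} complete the proof.
\end{proof}

For a dyadic cube $Q$ of side $\ell$, let $\widehat Q=Q\times(0,\ell]$. By Lemma~\ref{lem:pp} and Carleson's imbedding theorem \cite[Chapter~II]{Stein}, it remains to prove
\begin{equation}\label{carl}
\iint_{\widehat Q}|\gamma_t(x)|^2\,\frac{dx\,dt}t\lesssim|Q|
\end{equation}
for all dyadic $Q$. For this we construct test functions.

\begin{lemma}\label{lem:test}
There is a constant $C_1$ such that, for every dyadic cube $Q$ and unit vector $w\in\W$, there is $h\in L^2\otimes\W$ with
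\[
\|h\|^2\le C_1|Q|,\qquad|h_Q-w|\le\frac12,\qquad\iint_{\widehat Q}|\gamma_tE_th|^2\,\frac{dx\,dt}t\lesssim|Q|.
\]
\end{lemma}

\begin{proof}
Let $\tau=\varepsilon\ell$, with $0<\varepsilon<1$ to be chosen, and set
\[
g=1_{3Q}w,\qquad u=\Theta_\tau g,\qquad h=g-\tau^mDu.
\]
By \eqref{unif}, the norms $\|u\|$, $\tau^m\|Du\|$, and $\|h\|$ are $O(|Q|^{1/2})$, uniformly in $\varepsilon$. Taking $P=D$ and $s=\varepsilon^{1/2}$ in \eqref{avg}, we find $|h_Q-w|\lesssim\varepsilon^{1/4}$. We fix $\varepsilon$, independent of $Q$ and $w$, so that the second assertion holds.

For $x\in Q$ and $t\le\ell$ we have $E_tg(x)=w$, and so
\[
\gamma_tE_th=\Theta_th-(\Theta_t-\gamma_tE_t)(h-g)+\Theta_t(w-g)\quad\text{on }\widehat Q.
\]
The equation for $u$ reads $(a^{-1}u,\varphi)=\tau^m(bh,D\varphi)$. Comparing with \eqref{deftheta} gives $\Theta_th=(t/\tau)^mR_tu$, so the first term has norm $O((t/\ell)^m|Q|^{1/2})$. The second term is controlled by Lemma~\ref{lem:pp}, since $h-g\in\ran(D)$. The field $w-g$ vanishes on $3Q$, so by \eqref{off} the third term has norm $O(e^{-c\ell/t}|Q|^{1/2})$ in $L^2(Q)$. Squaring and integrating in $t$ gives the last assertion.
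\end{proof}

We now prove \eqref{carl} by the stopping time argument of \cite{AHLMT}. Put $C_2=\sqrt{32}\,C_1$ and $\sigma=1/(8C_2)$. Using the operator norm, cover the nonzero linear maps $\W\to\U$ by finitely many cones
\[
\mathcal K_\nu=\{\gamma\ne0:\big|\gamma/|\gamma|-\nu\big|\le\sigma\},\qquad|\nu|=1.
\]
Fix $\nu$ and $0<t_0<1$. Let $\lambda$ be the restriction of the measure $|\gamma_t(x)|^2\,dx\,dt/t$ to the set where $\gamma_t(x)\in\mathcal K_\nu$ and $t_0<t<1/t_0$. By \eqref{gam}, $\Lambda=\sup_Q\lambda(\widehat Q)/|Q|$ is finite. It suffices to bound $\Lambda$ independently of $t_0$.

Choose unit vectors $w$ and $w'$ with $\nu^*w'=w$, so that $|\nu y|\ge\Re\langle y,w\rangle$ for all $y\in\W$. Given $Q$, take $h$ from Lemma~\ref{lem:test}. Let $\{Q'\}$ be the maximal dyadic subcubes of $Q$ for which
\[
\frac1{|Q'|}\int_{Q'}|h|>C_2\qquad\text{or}\qquad\Re\langle h_{Q'},w\rangle<\frac14.
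\]
The union $X$ of the cubes satisfying the first condition has measure at most $C_1|Q|/C_2^2=|Q|/(32C_1)$. With $Y=Q\setminus\bigcup Q'$, we have
\[
\frac{|Q|}2\le\Re\int_Q\langle h,w\rangle\le\frac{|Q|}4+\int_{X\cup Y}|h|\le\frac{|Q|}4+(C_1|Q|)^{1/2}(|X|+|Y|)^{1/2}.
\]
Hence $|Y|\ge\beta|Q|$, where $\beta=1/(32C_1)$.

If $(x,t)\in\widehat Q\setminus\bigcup\widehat{Q'}$, then $y=E_th(x)$ satisfies $|y|\le C_2$ and $\Re\langle y,w\rangle\ge1/4$. If also $\gamma_t(x)\in\mathcal K_\nu$, then
\[
|\gamma_t(x)y|\ge|\gamma_t(x)|\,(|\nu y|-\sigma|y|)\ge\tfrac18|\gamma_t(x)|.
\]
Lemma~\ref{lem:test} therefore gives
\[
\lambda(\widehat Q)\le C|Q|+\sum_{Q'}\lambda(\widehat{Q'})\le C|Q|+\Lambda(1-\beta)|Q|.
\]
Thus $\Lambda\le C/\beta$. This proves \eqref{carl}, and with it Theorem~\ref{thm:sq} on $\R^n$.

\subsection{From the whole space to a domain}\label{step3}

Now let $\Omega$ be bounded. Extend $a$ and $b$ by the identity outside $\Omega$, and let $\Theta_t^0$ denote the corresponding operator on $\R^n$. Put
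\[
\Sigma_\rho=\{x\in\R^n:\dist(x,\partial\Omega)<\rho\},\qquad\Omega_\rho=\{x\in\Omega:\dist(x,\partial\Omega)>\rho\}.
\]
The next lemma shows that $\Theta_t$ and $\Theta^0_t$ differ only through the data in a boundary layer. It holds for every realization, regular or not.

\begin{lemma}\label{lem:comp}
There is $c>0$ such that, for $g\in L^2(\R^n)\otimes\W$ and $t>0$,
\[
\|\Theta_t(g|_\Omega)-\Theta_t^0g\|_{L^2(\Omega)}^2\lesssim\sum_{j\ge1}e^{-cj}\int_{\Sigma_{jt}}|g|^2.
\]
\end{lemma}

\begin{proof}
Let $y=\Theta_t^0g$, and let $M$ and $M'$ be the cutoff operators at scale $t$ for $U=\Omega_{3t}$ and $U=\Omega_{5t}$. They use only the values of a field in $\Omega$, and they produce fields with compact support in $\Omega$. By mollification, such fields belong to the domain of the minimal realization, and so to $\dom D$.

Put $z=My$, and consider the residual
\[
F(\varphi)=\fa_t(z,\varphi)-t^m(bg,D\varphi),\qquad\varphi\in\dom D.
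\]
The field $M'\varphi$ is supported in $\Omega_{3t}$, where $z=y$, and it is a test function for the equation defining $y$. Thus $F(M'\varphi)=0$, and $F(\varphi)=F(\varphi-M'\varphi)$. Since $\varphi-M'\varphi$ vanishes on $\Omega_{5t}$, two applications of \eqref{cutbd} give
\[
|F(\varphi)|^2\lesssim I\int_\Omega e_t(\varphi),\qquad I=\int_{\Sigma_{7t}}\big(e_t(y)+|g|^2\big).
\]
But $F(\varphi)=\fa_t(z-\Theta_t(g|_\Omega),\varphi)$, so coercivity yields $\|z-\Theta_t(g|_\Omega)\|^2\lesssim I$. Also $z-y$ vanishes on $\Omega_{3t}$, so $\|z-y\|_{L^2(\Omega)}^2\lesssim I$ by \eqref{cutbd}.

It remains to bound $I$. Split $g$ into its restrictions to the sets $\Sigma_{jt}\setminus\Sigma_{(j-1)t}$, $j\ge1$. Apply Lemma~\ref{lem:off} to those with $j>8$ and \eqref{unif} to the others. The triangle and Cauchy--Schwarz inequalities then give the stated sum.
\end{proof}

Let $D$ be regular and $v\in\ran(D)$. Take $\psi$ from Lemma~\ref{lem:pot} and extend it to $\Psi\in H^m(\R^n)$ with $\|\Psi\|_m\lesssim\|v\|$. By \eqref{gain}, the part of the integral \eqref{sq} with $t\ge1$ is bounded by a multiple of $\|\psi\|^2$. So we assume $t<1$.

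Let $\Phi_t(x)$ be the mean of $|\nabla^m\Psi|$ over $B(x,3t)$. Since $\Omega$ is Lipschitz, $|\Sigma_\rho\cap B(x,s)|\lesssim\rho s^{n-1}$ for all $\rho,s>0$. Hence $1_{\Sigma_{jt}}(x)\,dx\,dt/t$ is a Carleson measure with norm $O(j)$. Carleson's theorem and the maximal theorem give
\begin{equation}\label{layer}
\int_0^1\int_{\Sigma_{jt}}\Phi_t^2\,\frac{dx\,dt}t\lesssim j\|\nabla^m\Psi\|^2,\qquad j\ge1.
\end{equation}

Next we mollify $\Psi$ without violating the boundary condition. Let $x_0\in\Gamma$, let $\mathcal B=B(x_0,2t)$, and let $\phi\in H^1(\R^n)$ have zero trace on $\Gamma$. The trace and Poincar\'e inequalities in $W^{1,1}$ give
\[
\int_{\Gamma\cap B(x_0,t)}|\phi-\phi_{\mathcal B}|\,d\mathcal H^{n-1}\lesssim\int_{\mathcal B}|\nabla\phi|.
\]
As $\Gamma$ is thick, this bounds $t^{n-1}|\phi_{\mathcal B}|$, and so $\int_{\mathcal B}|\phi|\lesssim t\int_{\mathcal B}|\nabla\phi|$. Applying this successively to the derivatives of $\Psi$ of order less than $m$, we obtain
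\begin{equation}\label{near}
|\nabla^i(\eta_t*\Psi)(x)|\lesssim t^{m-i}\Phi_t(x)\qquad\text{if }\dist(x,\Gamma)\le t,\quad0\le i\le m.
\end{equation}
For $i=m$ this holds at every $x$.

Choose a smooth $\chi_t$ which vanishes near $\Gamma$, equals $1$ where $\dist(x,\Gamma)\ge t$, and satisfies $|\nabla^i\chi_t|\lesssim t^{-i}$. If $\Gamma$ is empty, take $\chi_t=1$. Set $\Psi_t=\chi_t(\eta_t*\Psi)$. Its restriction to $\Omega$ belongs to $\dom D$ by Definition~\ref{def:reg}. From \eqref{near},
\[
|D\Psi_t|\lesssim\Phi_t,\qquad t^{-m}|\Psi_t-\eta_t*\Psi|\lesssim1_{\Sigma_t}\Phi_t.
\]
The second inequality, with \eqref{planch} and \eqref{layer}, gives
\begin{equation}\label{approx}
\int_0^1t^{-2m}\|\Psi-\Psi_t\|^2\,\frac{dt}t\lesssim\|\nabla^m\Psi\|^2.
\end{equation}

Finally, we apply \eqref{gain} to $\Psi-\Psi_t$, both on $\Omega$ and on $\R^n$, and Lemma~\ref{lem:comp} to $g=D\Psi_t$. The result is
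\[
\|\Theta_tv\|^2\lesssim\|\Theta_t^0D\Psi\|^2+t^{-2m}\|\Psi-\Psi_t\|^2+\sum_{j\ge1}e^{-cj}\int_{\Sigma_{jt}}\Phi_t^2.
\]
Integrate over $0<t<1$ against $dt/t$. The three terms are bounded by multiples of $\|\Psi\|_m^2$, by Section~\ref{step2}, \eqref{approx}, and \eqref{layer}, respectively. This proves Theorem~\ref{thm:sq}, and so Theorem~\ref{thm:main}.

\section*{Appendix 1. Proof of the regular decomposition}

In this appendix we prove Theorem~\ref{thm:reg}. We combine the Nullstellensatz with kernels supported in a cone, a method which goes back to Smith \cite{Smith} in the case of injective symbols. See \cite{GS} for related results on operators of constant rank over $\C$.

By hypothesis the minors generating $\mathfrak J$ have no common zero other than the origin. So there is $N$ such that $\mathfrak J$ contains all the monomials $\zeta^\alpha$ with $|\alpha|=N$. Let $A_\alpha$ and $G_\alpha$ be the differential operators associated with them by Lemma~\ref{lem:alg}.

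Let $\mathcal C$ be an open convex cone and let $\varepsilon>0$. Take $\vartheta\in C_0^\infty(\mathcal C\cap B(0,\varepsilon/N))$ with integral $1$, and define
\[
h_i(x)=\int_0^1s^{-n}(x_i\vartheta)(x/s)\,ds,\qquad i=1,\dots,n.
\]
Then $\hat h_i(\xi)=\int_0^1\widehat{x_i\vartheta}(s\xi)\,ds$. It follows that $|\hat h_i(\xi)|\lesssim(1+|\xi|)^{-1}$ and $\delta-\vartheta=\sum_i\partial_ih_i$. The $N$th convolution power of this identity has the form
\[
\delta=\theta+\sum_{|\alpha|=N}\partial^\alpha k_\alpha,\qquad|\hat k_\alpha(\xi)|\lesssim(1+|\xi|)^{-N},
\]
where $\theta$ is smooth, and $\theta$ and the $k_\alpha$ are supported in $\bar{\mathcal C}\cap\bar B(0,\varepsilon)$.

Given $u\in\dom D$, let $u_0$ and $u_1$ be the extensions of $u$ and $Du$ by zero, and put
\[
p_\alpha=k_\alpha*u_0\in H^N(\R^n),\qquad w=\theta*u_0+\sum_\alpha G_\alpha k_\alpha*u_1\in H^m(\R^n).
\]
By \eqref{cramer},
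\begin{equation}\label{locdec}
u_0=\sum_\alpha A_\alpha p_\alpha+w
\end{equation}
on any open set where $k_\alpha*(Du_0-u_1)=0$ for all $\alpha$.

Since $\Omega$ is Lipschitz, we can choose open sets $O_1,\dots,O_J$ covering $\bar\Omega$, functions $\chi_j\in C_0^\infty(\R^n)$ equal to $1$ on $O_j$, open convex cones $\mathcal C_j$, and $\varepsilon_0>0$, with the following property. If $x\in\bar\Omega$ is within distance $\varepsilon_0$ of $\supp\chi_j$, and $y\in\bar{\mathcal C}_j$ with $0<|y|\le\varepsilon_0$, then $x+y\in\Omega$. For $\varepsilon<\varepsilon_0$ define, on $\Omega$,
\[
T_ju=\sum_\alpha A_\alpha(\chi_jp_\alpha)+\chi_jw,
\]
where the cone $\mathcal C$ is chosen as follows.

For the maximal realization, take $\mathcal C=-\mathcal C_j$. The distribution $Du_0-u_1$ is supported in $\partial\Omega$, while at points of $\Omega$ near $\supp\chi_j$ the convolutions use only values inside $\Omega$. So \eqref{locdec} holds at these points. Moreover, $T_ju\in\ker(D)+H^m(\Omega)$.

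For the minimal realization, take $\mathcal C=\mathcal C_j$. Now $Du_0=u_1$, so \eqref{locdec} holds everywhere. The fields $\chi_jp_\alpha$ and $\chi_jw$ are supported in $\bar\Omega$, and hence belong to $H_0^N(\Omega)$ and $H_0^m(\Omega)$. Thus $A_\alpha(\chi_jp_\alpha)$ is an $L^2$ limit of fields in $C_0^\infty(\Omega)$ annihilated by $D$. Therefore $T_ju\in\ker(D)+H^m_0(\Omega)$.

In both cases $T_j$ maps $\dom D$ into itself, and $u-T_ju$ vanishes on $O_j\cap\Omega$. Furthermore, if $u$ vanishes on $O\cap\Omega$ for an open set $O$, then $T_ju$ vanishes at the points $x\in\Omega$ with $\bar B(x,\varepsilon)\subset O$. It follows that $(I-T_J)\cdots(I-T_1)u$ vanishes at every $x\in\Omega$ for which $\bar B(x,J\varepsilon)$ lies in one of the $O_j$. For small $\varepsilon$ this is all of $\Omega$. Hence
\[
u=\sum_{j=1}^JT_j(I-T_{j-1})\cdots(I-T_1)u.
\]
This gives \eqref{regdec}, with $\Gamma=\emptyset$ for the maximal realization and $\Gamma=\partial\Omega$ for the minimal one. The other requirement of Definition~\ref{def:reg} is immediate in both cases, and the proof is complete.

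\begin{thebibliography}{99}

\bibitem{ADM} D. Albrecht, X. Duong, and A. McIntosh, Operator theory and harmonic analysis, Proc. Centre Math. Appl. Austral. Nat. Univ. 34 (1996), 77--136.

\bibitem{AFW} D. N. Arnold, R. S. Falk, and R. Winther, Finite element exterior calculus: from Hodge theory to numerical stability, Bull. Amer. Math. Soc. 47 (2010), 281--354.

\bibitem{AH} D. N. Arnold and K. Hu, Complexes from complexes, Found. Comput. Math. 21 (2021), 1739--1774; arXiv:2005.12437.

\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, and Ph. Tchamitchian, The solution of the Kato square root problem for second order elliptic operators on $\R^n$, Ann. of Math. 156 (2002), 633--654.

\bibitem{AHMT} P. Auscher, S. Hofmann, A. McIntosh, and Ph. Tchamitchian, The Kato square root problem for higher order elliptic operators and systems on $\R^n$, J. Evol. Equ. 1 (2001), 361--385.

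\bibitem{AT} P. Auscher and Ph. Tchamitchian, Square roots of elliptic second order divergence operators on strongly Lipschitz domains: $L^2$ theory, J. Anal. Math. 90 (2003), 1--12.

\bibitem{AKM1} A. Axelsson, S. Keith, and A. McIntosh, Quadratic estimates and functional calculi of perturbed Dirac operators, Invent. Math. 163 (2006), 455--497.

\bibitem{AKM2} A. Axelsson, S. Keith, and A. McIntosh, The Kato square root problem for mixed boundary value problems, J. London Math. Soc. 74 (2006), 113--130.

\bibitem{BEH} S. Bechtel, M. Egert, and R. Haller-Dintelmann, The Kato square root problem on locally uniform domains, Adv. Math. 375 (2020), 107410.

\bibitem{CH} A. \v{C}ap and K. Hu, BGG sequences with weak regularity and applications, Found. Comput. Math. 24 (2024); arXiv:2203.01300.

\bibitem{CM} M. Costabel and A. McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, Math. Z. 265 (2010), 297--320.

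\bibitem{EHT} M. Egert, R. Haller-Dintelmann, and P. Tolksdorf, The Kato square root problem for mixed boundary conditions, J. Funct. Anal. 267 (2014), 1419--1461.

\bibitem{GS} F. Gmeineder and S. Schiffer, Natural annihilators and operators of constant rank over $\C$, arXiv preprint (2022).

\bibitem{HMP} T. Hyt\"onen, A. McIntosh, and P. Portal, Holomorphic functional calculus of Hodge--Dirac operators in $L^p$, J. Evol. Equ. 11 (2011), 71--105.

\bibitem{Kato} T. Kato, Fractional powers of dissipative operators, J. Math. Soc. Japan 13 (1961), 246--274.

\bibitem{Mc72} A. McIntosh, On the comparability of $A^{1/2}$ and $A^{*1/2}$, Proc. Amer. Math. Soc. 32 (1972), 430--434.

\bibitem{Mc82} A. McIntosh, On representing closed accretive sesquilinear forms as $(A^{1/2}u,A^{*1/2}v)$, in Coll\`ege de France Seminar, Vol.~III, Res. Notes in Math. 70, Pitman, 1982, 252--267.

\bibitem{Mc86} A. McIntosh, Operators which have an $H_\infty$ functional calculus, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.

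\bibitem{PS1} D. Pauly and M. Schomburg, Hilbert complexes with mixed boundary conditions, Part 1: de Rham complex, Math. Methods Appl. Sci. 45 (2022); arXiv:2106.03448.

\bibitem{PS2} D. Pauly and M. Schomburg, Hilbert complexes with mixed boundary conditions, Part 2: elasticity complex, Math. Methods Appl. Sci. 45 (2022).

\bibitem{PS3} D. Pauly and M. Schomburg, Hilbert complexes with mixed boundary conditions, Part 3: biharmonic complexes, Math. Methods Appl. Sci. 47 (2024).

\bibitem{Raita} B. Rai\c{t}\u{a}, Potentials for $\mathscr A$-quasiconvexity, Calc. Var. Partial Differential Equations 58 (2019), 105.

\bibitem{Smith} K. T. Smith, Formulas to represent functions by their derivatives, Math. Ann. 188 (1970), 53--77.

\bibitem{Stein} E. M. Stein, Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals, Princeton University Press, 1993.

\bibitem{Widman} K.-O. Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971), 299--308.

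\end{thebibliography}

\end{document}
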